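\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Mat}{\mathrm{M}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\FJ}{\mathrm{FJ}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\tm}{\tilde{\mathfrak m}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\trs}{{}^t}

\numberwithin{equation}{section}
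\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\title{On the Ikeda lifting of arbitrary cusp forms on $\PGL_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a cuspidal automorphic representation of $\PGL_2$ over a number field, we determine all of its Ikeda liftings to the symplectic or metaplectic group of rank $m$. We show that each occurs with multiplicity one, compute its nondegenerate Fourier coefficients, and decide when it is cuspidal. Supercuspidal components and Maass forms are allowed.
\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

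The Ikeda lifting \cite{I2} produces Siegel cusp forms of high degree whose Fourier coefficients can be written down from one modular form of half-integral weight. Ikeda and Yamana \cite{IY} extended it to Hilbert cusp forms having no supercuspidal local component. We treat here every cuspidal automorphic representation of $\PGL_2$ over every number field.

Let $F$ be a number field with ad\`ele ring $\A$, and fix a nontrivial character $\psi$ of $\A/F$. Let $\chi_t$ be the local or global quadratic character attached to $\sqrt t$. We write $\Sym_m$ for the space of symmetric matrices of size $m$, regarded as quadratic forms, and put
\[X_m=\Sym_m\cap\GL_m,\qquad \xi[a]=\trs a\xi a,\qquad \psi^\xi(b)=\psi(\tr(\xi b)).\]
The Siegel parabolic subgroup $P_m$ of the symplectic group $Sp_m\subset\GL_{2m}$ is generated by
\[\fm(a)=\begin{pmatrix}a&0\\0&\trs a^{-1}\end{pmatrix},\qquad \fn(b)=\begin{pmatrix}1_m&b\\0&1_m\end{pmatrix}\qquad(a\in\GL_m,\ b\in\Sym_m).\]
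Let $\Mp_m(F_v)$ and $\Mp_m(\A)$ be the metaplectic double covers. The Weil index of $\psi$ defines a genuine character $\gamma$ of the inverse image of $P_m$. For a finite place $v$ and a quasi-character $\mu$ of $F_v^\times$, let $I_m(\mu)$ be the representation of $\Mp_m(F_v)$ obtained from $\gamma^m\cdot(\mu\circ\det)$ by normalized induction. It factors through $Sp_m(F_v)$ when $m$ is even. The Fourier coefficients of a smooth function $\varphi$ on $Sp_m(F)\backslash\Mp_m(\A)$ are
\[W_\xi(g,\varphi)=\int_{\Sym_m(F)\backslash\Sym_m(\A)}\varphi(\fn(b)g)\overline{\psi^\xi(b)}\,db,\qquad W_\xi(\varphi)=W_\xi(1,\varphi).\]

Let $v$ be any place and $\pi_v$ an infinite dimensional irreducible unitary representation of $\PGL_2(F_v)$. Put
\[\delta_v(t)=\chi_t(-1)\,\varepsilon(\tfrac12,\pi_v\otimes\chi_t)\in\{\pm1\}\qquad(t\in F_v^\times),\]
and call $\delta_v(\det\xi)$ the \emph{sign} of $\xi\in X_m(F_v)$. Two nondegenerate forms of rank $m$ are \emph{adjacent} if they represent a common nondegenerate form of rank $m-1$. A \emph{class} is an equivalence class $\Omega_v\subset X_m(F_v)$ for the relation generated by ``adjacent and of the same sign''. We write $\delta(\Omega_v)$ for the sign of its elements. The classes are listed in Lemma \ref{lem:classes}. There is only one unless $\pi_v$ is a discrete series.

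By Waldspurger's theory, $\pi_v$ corresponds to one or two representations of $\Mp_1(F_v)$. A \emph{compatible system} on a representation $\Pi$ of $\Mp_m(F_v)$ is a $\GL_m(F_v)$-equivariant family of functionals
\[w_\xi\in\Wh_\xi(\Pi):=\mathrm{Hom}_{\Sym_m(F_v)}(\Pi\circ\fn,\psi_v^\xi)\qquad(\xi\in X_m(F_v))\]
whose Fourier-Jacobi integrals are Whittaker functions of those representations (Definition \ref{def:system}). Its \emph{support} is the set of $\xi$ with $w_\xi\neq0$.

\begin{theorem}\label{thm:local}
Let $\Omega_v$ be a class. Up to isomorphism, at most one irreducible representation $A_m(\pi_v,\Omega_v)$ of $\Mp_m(F_v)$ carries a compatible system with support $\Omega_v$. The system is unique up to a scalar independent of $\xi$, and $\Wh_\xi(A_m(\pi_v,\Omega_v))=\CC w_\xi$ for all $\xi\in X_m(F_v)$. The representation determines $\pi_v$ and $\Omega_v$. It exists and is unitary whenever $v$ is finite or $\pi_v$ is a discrete series.
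\end{theorem}

Now let $\pi=\otimes'_v\pi_v$ be an irreducible cuspidal automorphic representation of $\PGL_2(\A)$. For almost all $v$ the component $\pi_v$ is an unramified principal series $I(\mu_v,\mu_v^{-1})$, and then $A_m(\pi_v,X_m(F_v))=I_m(\mu_v)$. Let $\cA_m(\pi)$ be the sum of all irreducible subrepresentations of the space of automorphic forms on $\Mp_m(\A)$ whose component at almost every $v$ is $I_m(\mu_v)$. A family of classes $\Omega=(\Omega_v)_v$ is called \emph{coherent} if $\prod_v\delta(\Omega_v)=1$.

Let $c_t$ $(t\in F^\times)$ be the Fourier coefficients of the cusp forms on $\Mp_1(\A)$ attached to $\pi$, defined in \eqref{eq:ct}. One has $c_t\neq0$ if and only if $L(\frac12,\pi\otimes\chi_t)\neq0$.

\begin{theorem}\label{thm:global}
If $\Omega$ is coherent, then $A_m(\pi_v,\Omega_v)$ exists for every $v$. Put $A_m(\pi,\Omega)=\otimes'_vA_m(\pi_v,\Omega_v)$. The space $\cA_m(\pi)$ consists of square-integrable forms and has the multiplicity free decomposition
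\[\cA_m(\pi)\simeq\bigoplus_{\Omega\text{ coherent}}A_m(\pi,\Omega).\]
The embedding $i$ of $A_m(\pi,\Omega)$ can be scaled so that
\begin{equation}\label{eq:main}
W_\xi(i(\otimes_vf_v))=c_{\det\xi}\prod_vw_\xi(f_v)\qquad\text{for all }\xi\in X_m(F).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:cusp}
For a coherent family $\Omega$ the following are equivalent:
\begin{enumerate}
\item $A_m(\pi,\Omega)$ is cuspidal;
\item $W_\xi$ vanishes on $A_m(\pi,\Omega)$ whenever $\det\xi=0$;
\item $L(\frac12,\pi\otimes\chi_{\det\xi})=0$ for every isotropic $\xi\in X_m(F)$ which lies in all $\Omega_v$.
\end{enumerate}
If $m\geq3$, they hold if and only if some $\Omega_v$ consists of anisotropic forms. If $m\geq5$, they hold if and only if there is a real place $v$ at which $\pi_v$ is a discrete series and $\Omega_v$ consists of definite forms.
\end{theorem}

For example, an even Hecke-Maass cusp form for $\SL_2(\mathbb Z)$ has exactly one lifting in each degree, and this lifting is not cuspidal for $m\geq3$. An extension to Maass forms is suggested at the end of the introduction of \cite{IY}. It exists, but in this example it is not given by a series over nondegenerate matrices alone.

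Suppose next that $F$ is totally real and that $\psi_v(x)=e^{2\pi\sqrt{-1}x}$ at the real places. Let $\kappa=(\kappa_v)_{v\mid\infty}$ be a tuple of positive integers. Let $\mathfrak C_{2\kappa}$ be the space of Hilbert cusp forms of weight $2\kappa$ on $\PGL_2(\A)$, and $\mathfrak C^{(m)}_{\kappa+m/2}$ the space of Hilbert-Siegel cusp forms of weight $\kappa+\frac m2$ on $\Mp_m(\A)$. As in \cite{IY}, an element $\mathcal F$ of the latter space is described by holomorphic functions $\mathcal F_\Delta(Z)$ on a product of Siegel upper half spaces, where $\Delta$ runs over the finite part of $\Mp_m(\A)$.

\begin{theorem}\label{thm:hol}
For each finite $v$ let $\pi_v$ be any infinite dimensional irreducible unitary representation of $\PGL_2(F_v)$, unramified for almost all $v$, and let $\Omega_v$ be any class. Then $\otimes'_{v<\infty}A_m(\pi_v,\Omega_v)$ occurs in $\mathfrak C^{(m)}_{\kappa+m/2}$ if and only if $\otimes'_{v<\infty}\pi_v$ occurs in $\mathfrak C_{2\kappa}$ and
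\[(-1)^{\sum_{v\mid\infty}\kappa_v}\prod_{v<\infty}\delta(\Omega_v)=1.\]
In that case the multiplicity is one, and the embedding sends $\otimes_vf_v$ to
\[\mathcal F_\Delta(Z)=\sum_\xi c_{\det\xi}\prod_{v<\infty}w_\xi(\Delta_vf_v)\prod_{v\mid\infty}|\det\xi|_v^{(2\kappa_v+m)/4}e^{2\pi\sqrt{-1}\tr(\xi Z_v)},\]
where $\xi$ runs over the totally positive definite elements of $X_m(F)$.
\end{theorem}

Theorems 1.1 and 1.2 of \cite{IY} are the case of Theorem \ref{thm:hol} in which no $\pi_v$ is supercuspidal and one particular class is taken wherever $\pi_v$ is special (Remark \ref{rem:IY}). We do not extend the transfer to inner forms given in Theorem 6.1 of \cite{IY}.

The cases $m=1,2$ go back to Waldspurger \cite{W1,W2} and Piatetski-Shapiro \cite{PS}; see also \cite{G}. For unitary groups, Yamana \cite{Y} lifted arbitrary Hilbert cusp forms in odd degree, and Takeda \cite{T} reached even degree by Fourier-Jacobi descent. The multiplicity formulas of Arthur \cite{Ar} and W.-W. Li \cite{Li} describe the discrete spectrum abstractly in terms of Arthur packets (see \cite{Ch} for the metaplectic packets). They give neither Fourier coefficients nor cuspidality, and we do not use them. Jiang and Liu \cite{JL} asked what becomes of the Ikeda lifting when $F$ is not totally real, and proved that it is never cuspidal if $F$ is totally imaginary and $m\geq6$ is even. Theorem \ref{thm:cusp} answers this question for every $F$.

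We take two ideas from \cite{IY}: the reduction to rank one by Fourier-Jacobi coefficients, and the comparison of Fourier coefficients along chains of adjacent forms. In \cite{IY} the local representations are known in advance, and the lifting is defined by its Fourier series. We argue in the opposite direction. We show that the unramified components alone force the shape \eqref{eq:main}, and we extract the remaining local representations from the Fourier coefficients. Existence comes from Fourier-Jacobi coefficients of a residual Eisenstein series, in the spirit of Ginzburg, Rallis and Soudry \cite{GRS2} and Liu \cite{Liu}. The link between cuspidality and anisotropy appears in \cite{GRS1}. Compatible systems are an analogue of the Kirillov model; a similar model for Speh representations is studied in \cite{LM}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}

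\subsection{Notation}

In local statements we write $k=F_v$ and drop the subscript $v$. For a finite set $S$ of places we write $\A=F_S\times\A^S$. Haar measures on $k$ are self-dual. The real number $\re\mu$ is defined by $|\mu(x)|=|x|^{\re\mu}$. We write $\xi\oplus\xi'$ for a block diagonal matrix, $0_n$ for the zero matrix of size $n$, and $H=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.

Unipotent subgroups and $Sp_m(F)$ are regarded as subgroups of the double cover, and $\tm(a)$ denotes an element above $\fm(a)$. In the notation of \cite[\S1]{IY}, $\gamma(\fm(a),\zeta)=\zeta\gamma^\psi(\det a)$. We have $\gamma^2=\chi_{-1}\circ\det$, and the ad\`elic character $\gamma$ is trivial on $P_m(F)$.

All representations are smooth, and irreducible ones are understood to be admissible. At archimedean places they are Fr\'echet representations of moderate growth, functionals are continuous, and tensor products are completed. By the Casselman-Wallach theorem \cite{Ca}, a Harish-Chandra module has exactly one such globalization, and we pass freely between the two. It follows that a continuous intertwining map out of an admissible representation of finite length has closed image.

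\subsection{Jacobi groups}

Let $m=r+n$. Let $Q_r$ be the standard parabolic subgroup of $Sp_m$ with Levi factor $\GL_r\times Sp_n$, and $U_r$ its unipotent radical. We embed $\Mp_n$ in $\Mp_m$ accordingly. For $x\in\Mat_{r,n}$ put $\fu(x)=\fm\left(\left(\begin{smallmatrix}1_r&x\\0&1_n\end{smallmatrix}\right)\right)\in U_r$. For $R\in X_r(k)$ the Weil representation $\omega_R$ of $\Mp_n(k)\ltimes U_r(k)$ on $\cS(\Mat_{r,n}(k))$ satisfies
\begin{equation}\label{eq:weil}
\begin{aligned}
\omega_R(\fu(y))\phi(x)&=\phi(x+y),\\
\omega_R\left(\fn\left(\left(\begin{smallmatrix}z&y\\ \trs y&b\end{smallmatrix}\right)\right)\right)\phi(x)&=\psi^R(z)\,\psi(2\tr(\trs xRy))\,\psi^{R[x]}(b)\,\phi(x),\\
\omega_R(p)\phi(x)&=\gamma(p)^r\chi_{\det R}(\det a)|\det a|^{r/2}\phi(xa),
\end{aligned}
\end{equation}
where $p=\tm(a)\in\Mp_n(k)$. For $R\in X_r(F)$ and $\phi\in\cS(\Mat_{r,n}(\A))$, the Fourier-Jacobi coefficient
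\[\FJ_R(\varphi,\phi)(g)=\int_{U_r(F)\backslash U_r(\A)}\varphi(ug)\sum_{x\in\Mat_{r,n}(F)}\overline{\omega_R(ug)\phi(x)}\,du\]
is a function on $Sp_n(F)\backslash\Mp_n(\A)$. It has uniform moderate growth if $\varphi$ has. Unfolding the sum gives, for every $T\in\Sym_n(F)$,
\begin{equation}\label{eq:unfold}
W_T(g,\FJ_R(\varphi,\phi))=\int_{\Mat_{r,n}(\A)}W_{R\oplus T}(\fu(x)g,\varphi)\,\overline{\omega_R(g)\phi(x)}\,dx
\end{equation}
(cf. \cite{I1}, \cite[\S7.6]{IY}).

For $\eta\in k^\times$ let $g\mapsto g^\eta$ be the unique lift to $\Mp_1(k)$ of the automorphism $g\mapsto\diag(\eta,1)^{-1}g\diag(\eta,1)$ of $\SL_2(k)$. Then
\[\fn(b)^\eta=\fn(b/\eta),\qquad\tm(a)^\eta=\chi_\eta(a)\tm(a).\]
For $\eta\in F^\times$ we obtain an automorphism of $\Mp_1(\A)$ which preserves $\SL_2(F)$.

\subsection{Waldspurger's correspondence}\label{ssec:wald}

We recall what we need from \cite{W1,W2}; see also \cite{G}. Let $\pi$ be an infinite dimensional irreducible unitary representation of $\PGL_2(k)$. The function $\delta$ is nonconstant if and only if $\pi$ is a discrete series. To each value $s$ of $\delta$ there corresponds an irreducible genuine unitary representation $\sigma^s$ of $\Mp_1(k)$, which determines $\pi$. The space $\Wh_t(\sigma^s)$ has dimension one if $\delta(t)=s$, and is zero otherwise. If $k$ is nonarchimedean and $\pi=I(\mu,\mu^{-1})$, then $|\re\mu|<\frac12$, $\delta=\mu(-1)$ and $\sigma^{\mu(-1)}=I_1(\mu)$.

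Put $\Sigma=\bigoplus_s\sigma^s$. For each $s$ choose a quasi-character $\mu^{(s)}$ such that $\tm(-1)$ acts on $\sigma^s$ by $\gamma(\tm(-1))\mu^{(s)}(-1)$, and write $\mu_t=\mu^{(\delta(t))}$. We can then choose nonzero $\Lambda_t\in\Wh_t(\Sigma)$ such that
\begin{equation}\label{eq:Lambda}
\Lambda_t\circ p=\gamma(p)\mu_t(a)^{-1}\Lambda_{ta^2}\qquad(p=\tm(a),\ a\in k^\times).
\end{equation}
A vector killed by all $\Lambda_t$ is zero. Indeed, the Hilbert completion of $\sigma^s$ has no nonzero $\fn(k)$-fixed vector, so Mackey theory realizes it on $L^2$-functions on $k^\times$, and evaluation of smooth vectors at $t$ gives elements of $\Wh_t(\sigma^s)$.

Let now $\pi$ be cuspidal. The representation $\sigma=\otimes'_v\sigma_v^{s_v}$ occurs in the space of cusp forms if and only if $\prod_vs_v=1$, and then it occurs once. Every irreducible genuine cuspidal representation which is not made of elementary theta series arises in this way from a unique $\pi$. Fix an embedding of each cuspidal $\sigma$. For $t\in F^\times$ take $s_v=\delta_v(t)$. If this $\sigma$ is cuspidal, define $c_t$ by
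\begin{equation}\label{eq:ct}
W_t(\otimes_vu_v)=c_t\prod_v\Lambda_t(u_v)\qquad(\otimes_vu_v\in\sigma),
\end{equation}
where $\Lambda_t$ is normalized as in \S\ref{ssec:dps} at almost all places. Otherwise put $c_t=0$. Waldspurger proved that $c_t\neq0$ if and only if $L(\frac12,\pi\otimes\chi_t)\neq0$. It follows from \eqref{eq:Lambda} that
\begin{equation}\label{eq:cta}
c_{ta^2}=c_t\prod_v\mu_{t,v}(a)^{-1}\qquad(a\in F^\times).
\end{equation}
For $m=1$, Theorems \ref{thm:global} and \ref{thm:cusp} follow from these facts and Lemma \ref{lem:klingen}.

\subsection{Adjacent quadratic forms}

\begin{lemma}\label{lem:adj}
Two elements of $X_m(F)$ are adjacent if they are adjacent over every $F_v$. Over a nonarchimedean local field, two elements of $X_m$ whose determinants lie in different square classes are adjacent.
\end{lemma}

\begin{proof}
If $\xi\oplus(-\xi')$ is isotropic, then $\xi$ and $\xi'$ represent a common nonzero scalar. Splitting it off and repeating, we see that $\xi$ and $\xi'$ are adjacent if and only if $\xi\oplus(-\xi')$ has Witt index at least $m-1$. The Hasse-Minkowski theorem gives the first assertion. In the second, the anisotropic kernel of $\xi\oplus(-\xi')$ has even dimension and nontrivial discriminant, so its dimension is $2$.
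\end{proof}

\begin{lemma}\label{lem:classes}
\begin{enumerate}
\item If $\pi$ is not a discrete series, then $X_m(k)$ is a class.
\item If $k=\RR$ and $\pi$ is a discrete series, then the classes are the $m+1$ sets of forms of given signature.
\item Let $k$ be nonarchimedean, $\pi$ a discrete series and $s=\pm1$. The forms of sign $s$ make up one class, unless $\delta^{-1}(s)$ is a single square class. In the latter case the classes of sign $s$ are the isometry classes of forms of sign $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), change the entries of a diagonal form one at a time. In (2) we have $\delta(t)=\delta(1)\sgn(t)$, and adjacent real forms whose determinants have the same sign are isometric. Part (3) follows from Lemma \ref{lem:adj} and the fact that adjacent forms whose determinants lie in the same square class are isometric.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
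\section{Degenerate Whittaker functionals}\label{sec:local}

\subsection{Compatible systems}

Fix a local representation $\pi$, and let $\Sigma$, $\mu_t$, $\Lambda_t$ be as in \S\ref{ssec:wald}. Let $\Pi$ be a representation of $\Mp_m(k)$. For a functional $\lambda$ on $\Pi$ we put
\[J(\lambda;f,\phi)=\int_{k^{m-1}}\lambda(\fu(x)f)\overline{\phi(x)}\,dx\qquad(f\in\Pi,\ \phi\in\cS(k^{m-1})).\]
The integral converges by moderate growth. Let $R\in X_{m-1}(k)$; we always write $\eta=\det R$. By \eqref{eq:weil}, if $\lambda\in\Wh_{R\oplus t}(\Pi)$, then $J$ is a $U_{m-1}(k)$-invariant functional on $\Pi\otimes\overline{\omega_R}$. For $p=\tm(a)\in\Mp_1(k)$ we have $\fu(x)p=p\fu(xa)$, and hence
\begin{equation}\label{eq:Jp}
J(\lambda;pf,\omega_R(p)\phi)=\gamma(p)^{1-m}\chi_\eta(a)|a|^{(1-m)/2}J(\lambda\circ p;f,\phi).
\end{equation}

\begin{definition}\label{def:system}
A family $w_\xi\in\Wh_\xi(\Pi)$, $\xi\in X_m(k)$, is a \emph{compatible system} if it satisfies the following conditions.
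\begin{enumerate}
\item[(a)] For $a\in\GL_m(k)$ and $p=\tm(a)$ we have
\[w_\xi\circ p=\gamma(p)^m\mu_{\det\xi}(\det a)^{-1}w_{\xi[a]}.\]
\item[(b)] For $R\in X_{m-1}(k)$, $f\in\Pi$ and $\phi\in\cS(k^{m-1})$ there is $u\in\Sigma$ such that, for all $t\in k^\times$ and $g\in\Mp_1(k)$,
\begin{equation}\label{eq:b}
|t|^{(1-m)/4}J(w_{R\oplus t};gf,\omega_R(g)\phi)=\Lambda_{t\eta}(g^\eta u).
\end{equation}
\end{enumerate}
\end{definition}

The vector $u$ is unique. Compatible systems on $\Pi$ form a vector space. Any other choice in \S\ref{ssec:wald} has the form $\rho(t)\Lambda_t$, and replaces $w_\xi$ by $\rho(\det\xi)w_\xi$. Thus the representations $A_m(\pi,\Omega)$ do not depend on that choice.

Definition \ref{def:system} and the next two lemmas will also be used for $k=F_S$. In that case $\Sigma$, $\Lambda_t$ and $\mu_t$ are the tensor products of the local objects.

\begin{lemma}\label{lem:reduce}
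Assume \textup{(a)}. For given $R,f,\phi,u$, the set of $t$ such that \eqref{eq:b} holds for all $g$ is a union of square classes. If \textup{(b)} holds for $R$, then it holds for $R[a]$ for every $a\in\GL_{m-1}(k)$.
\end{lemma}

\begin{proof}
Let $p=\tm(y)$ with $y\in k^\times$. By \eqref{eq:Jp} and \eqref{eq:Lambda}, replacing $g$ by $pg$ on either side of \eqref{eq:b} amounts to replacing $t$ by $ty^2$ and multiplying by $\gamma(p)\chi_\eta(y)\mu_{t\eta}(y)^{-1}$. This proves the first assertion.

Put $d=\det a$, $p=\tm(a\oplus1)$, $q=\tm(d)\in\Mp_1(k)$ and $\phi'(x)=\phi(a^{-1}x)$. Then $p$ commutes with $\Mp_1(k)$, and $g^{\eta d^2}=q^{-1}g^\eta q$. Therefore
\begin{align*}
J(w_{R[a]\oplus t};gf,\omega_{R[a]}(g)\phi)&=C\mu_{t\eta}(d)\,J(w_{R\oplus t};gpf,\omega_R(g)\phi'),\\
\Lambda_{t\eta d^2}(g^{\eta d^2}u)&=C'\mu_{t\eta}(d)\,\Lambda_{t\eta}(g^\eta qu),
\end{align*}
with nonzero $C,C'$ independent of $t$ and $g$. The second assertion follows.
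\end{proof}

The set $X_m(k)$ is a finite union of open $\GL_m(k)$-orbits. Under (a) the support is a union of orbits, and $\xi\mapsto w_\xi(f)$ is a smooth function. For $\Phi\in C_c^\infty(X_m(k))$ write $\Phi(\xi)=\int\hat\Phi(b)\psi^\xi(b)\,db$ with $\hat\Phi\in\cS(\Sym_m(k))$, and put
\[\Phi\cdot f=\int_{\Sym_m(k)}\hat\Phi(b)\,\fn(b)f\,db.\]
Every $\lambda\in\Wh_\xi(\Pi)$ satisfies
\begin{equation}\label{eq:mult}
\lambda(\Phi\cdot f)=\Phi(\xi)\lambda(f).
\end{equation}

\begin{lemma}\label{lem:kirillov}
Let $(w_\xi)$ satisfy \textup{(a)} and have support $\Omega$.
\begin{enumerate}
\item For $\Phi\in C_c^\infty(\Omega)$ there is $f_\Phi\in\Pi$ with $w_\xi(f_\Phi)=\Phi(\xi)$ for all $\xi$.
\item Suppose that $\bigcap_\xi\ker w_\xi=0$. Let $\xi\in X_m(k)$. Any linear functional $\lambda$ which satisfies \eqref{eq:mult} for all $\Phi$ and $f$ is a multiple of $w_\xi$.
\end{enumerate}
\end{lemma}

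\begin{proof}
The functions $\xi\mapsto w_\xi(f)$ form a module over $C_c^\infty(X_m(k))$ and have no common zero in $\Omega$. A partition of unity gives (1).

For (2) identify $f$ with the function $\xi'\mapsto w_{\xi'}(f)$. Take $\Phi$ supported in the orbit of $\xi$ with $\Phi(\xi)=1$. If $\xi\notin\Omega$, then $\Phi\cdot f=0$ for all $f$, so $\lambda=0$. If $\xi\in\Omega$, apply $\lambda$ to the identity $\Phi^2\cdot f=(\Phi f)\cdot f_\Phi$ to get $\lambda(f)=w_\xi(f)\lambda(f_\Phi)$.
\end{proof}

\subsection{Uniqueness}

\begin{lemma}\label{lem:kernel}
The common kernel of a compatible system is stable under $\Mp_m(k)$.
\end{lemma}

\begin{proof}
It is stable under the inverse image of $P_m(k)$ by (a). This group and $\Mp_1(k)$ generate $\Mp_m(k)$. Let $f$ lie in the kernel and $g\in\Mp_1(k)$. The vector $u$ in \eqref{eq:b} is killed by all $\Lambda_t$, so it is zero. As $\phi$ is arbitrary, $w_{R\oplus t}(\fu(x)gf)=0$ for all $R,t,x$. Thus $w_\xi(gf)=0$ whenever the upper left block of $\xi$ of size $m-1$ is invertible, and by continuity for all $\xi$.
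\end{proof}

\begin{proposition}\label{prop:unique}
Let $\Pi$ and $\Pi'$ be irreducible, with nonzero compatible systems $w$ and $w'$.
\begin{enumerate}
\item If the supports meet, then some isomorphism $\Pi\simeq\Pi'$ identifies $w$ with $w'$.
\item Every compatible system on $\Pi$ is a multiple of $w$.
\item The support $\Omega$ of $w$ is a class.
\item $\Wh_\xi(\Pi)=\CC w_\xi$ for all $\xi\in X_m(k)$, and $\Pi$ determines $\pi$ and $\Omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:kernel} the common kernels of $w$ and of $w'$ are zero. The common kernel of the system $(f,f')\mapsto w_\xi(f)-w'_\xi(f')$ is a closed subrepresentation of $\Pi\oplus\Pi'$ which meets both summands trivially. If the supports meet, it is nonzero by Lemma \ref{lem:kirillov}(1), so it is the graph of an isomorphism. This proves (1).

Let $\Pi'=\Pi$. If the supports meet, then $w'\in\CC w$ by (1) and Schur's lemma. If they were disjoint, the same argument would give $w+w'\in\CC w$, which is absurd. This proves (2).

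Let $R\oplus t$ and $R\oplus t'$ have the same sign $s$, and suppose that $w_{R\oplus t}\neq0$. Then some vector $u$ in \eqref{eq:b} has a nonzero component in $\sigma^s$. As $\sigma^s$ is irreducible, $\Lambda_{t'\eta}(g^\eta u)\neq0$ for some $g$, and so $w_{R\oplus t'}\neq0$. Hence $\Omega$ is a union of classes. Let $\Omega_1$ be one of them, of sign $s$. For each $R$ the set $\{t\mid R\oplus t\in\Omega_1\}$ is either $\{t\mid\delta(t\eta)=s\}$ or empty. Replacing $u$ by its $\sigma^s$-component or by $0$ accordingly, we see that $1_{\Omega_1}(\xi)w_\xi$ is a compatible system. By (2), $\Omega=\Omega_1$.

Lemma \ref{lem:kirillov}(2) gives $\Wh_\xi(\Pi)=\CC w_\xi$. Hence $\Pi$ determines $\Omega$. For $R\oplus t\in\Omega$ it also determines the left side of \eqref{eq:b}, as a function of $g$, up to a scalar. Any nonzero function of this kind is a Whittaker function of the twist of $\sigma^{\delta(\Omega)}$ by $g\mapsto g^\eta$. It determines $\sigma^{\delta(\Omega)}$, and hence $\pi$.
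\end{proof}

This proves Theorem \ref{thm:local} apart from its last sentence, which is proved in \S\ref{ssec:exist}.

\subsection{Degenerate principal series}\label{ssec:dps}

Let $k$ be nonarchimedean and $\pi=I(\mu,\mu^{-1})$. Let $\mathsf s$ be the standard lift of $\left(\begin{smallmatrix}0&1_m\\-1_m&0\end{smallmatrix}\right)$. For $h\in I_m(\mu)$ the normalized Jacquet integral is the stable integral
\[w^\mu_\xi(h)=b_m(\mu)\frac{|\det\xi|^{(m+1)/4}}{L(\frac12,\mu\chi_{\det\xi})}\int_{\Sym_m(k)}h(\mathsf s\,\fn(b))\overline{\psi^\xi(b)}\,db.\]
Here $b_m(\mu)\neq0$ is the product of $L$-factors, independent of $\xi$, given in \cite[\S1]{IY}. On $\Sigma=I_1(\mu)$ we take $\mu_t=\mu$ and $\Lambda_t=w^\mu_t$.

\begin{proposition}\label{prop:dps}
\begin{enumerate}
\item $I_m(\mu)$ is irreducible and unitary, and $(w^\mu_\xi)$ is a compatible system with support $X_m(k)$. If $k$ is not dyadic, $\mu$ and $\psi$ are unramified and $\xi$ is unimodular, then $w^\mu_\xi$ takes the value $1$ on the normalized spherical vector.
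\item For $m=r+n$ and $R\in X_r(k)$, the space of $U_r(k)$-coinvariants of $I_m(\mu)\otimes\overline{\omega_R}$ is isomorphic to $I_n(\mu\chi_{\det R})$.
\item The normalized Jacquet module of $I_m(\mu)$ along $Q_r$ has a filtration whose quotients are indexed by the pairs $a,b\geq0$ with $a+b=r$. On the quotient of index $(a,b)$, a lift of the scalar matrix $y\in\GL_r(k)$ acts by $\gamma^m$ times
\[\mu(y)^{a-b}|y|^{-(a(m-a)+b(m-b))/2}.\]
The quotients of index $(m,0)$ and $(0,m)$ are one dimensional.
\end{enumerate}
\end{proposition}

\begin{proof}
Everything in (1) except condition (b) is in \cite[\S5.2]{IY}. By \cite[\S\S7.3--7.4]{IY}, for given $R,f,\phi$ there is $h'\in I_1(\mu\chi_\eta)$ such that the left side of \eqref{eq:b} equals $w_t^{\mu\chi_\eta}(gh')$ for all $t$ and $g$. Write $h'(g)=u(g^\eta)$ with $u\in I_1(\mu)$. The substitution $b\mapsto\eta b$ shows that $w_t^{\mu\chi_\eta}(gh')=Cw^\mu_{t\eta}(g^\eta u)$ with $C$ independent of $t$ and $g$. This gives (b).

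Part (2) is known (cf. \cite{We}, \cite[\S2.3]{At}), and we recall the argument. View $I_m(\mu)$ as a space of sections over the variety of Lagrangian subspaces $L$. Let $E$ be the isotropic subspace stabilized by $Q_r$, so that the center $Z$ of $U_r$ is the symmetric square of $E$. If $L\cap E\neq0$, then the subgroup $(L\cap E)\cdot E$ of $Z$ fixes $L$ and acts trivially on the fiber, while $\psi^R$ is nontrivial on it. So only the open set $L\cap E=0$ contributes to the $(Z,\psi^R)$-coinvariants. The group $Sp_nU_r$ is transitive on this set with stabilizer $P_nY$, where $Y$ consists of the elements in the second line of \eqref{eq:weil} with $z=0$ and $b=0$. The stabilizer acts on the fiber by $\gamma^m\mu(\det)|\det|^{(m+1)/2}$. By \eqref{eq:weil}, the restriction of $\omega_R$ to the cover of $P_nU_r$ is compactly induced from the character $\gamma^r\chi_{\det R}(\det)|\det|^{r/2}\psi^R$ of the cover of $P_nYZ$. Induction in stages identifies the $(Z,\psi^R)$-coinvariants with $\omega_R\otimes I_n(\mu\chi_{\det R})$, and (2) follows.

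Part (3) is the geometric lemma; see \cite{KR,HM}. Apart from the factor $\gamma^m$, the $\GL_r$-part of the quotient of index $(a,b)$ is induced from the character $(\mu|\cdot|^{-(m-a)/2})\circ\det\boxtimes(\mu^{-1}|\cdot|^{-(m-b)/2})\circ\det$ of $\GL_a\times\GL_b$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Fourier-Jacobi coefficients}\label{sec:FJ}

\subsection{A larger space of functions}

Let $\pi$ be cuspidal. From now on $S$ denotes a finite set of places which contains the archimedean and dyadic places and those where $\pi$ or $\psi$ is ramified. Put
\[I_m^S=\otimes'_{v\notin S}I_m(\mu_v),\qquad w_\xi^S=\otimes_{v\notin S}w^{\mu_v}_\xi\quad(\xi\in X_m(F)).\]
The functional $w^S_\xi$ is a basis of the space of $\psi^\xi$-equivariant functionals on $I^S_m$.

A Fourier-Jacobi coefficient is not known in advance to be finite under the center of the enveloping algebra. We therefore work in the space $\cV_m$ of all smooth functions of uniform moderate growth on $Sp_m(F)\backslash\Mp_m(\A)$. Put
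\[\cM_m^S=\mathrm{Hom}_{\Mp_m(\A^S)}(I_m^S,\cV_m).\]
The group $\Mp_m(F_S)$ acts on this space. So do the operators $\Phi\cdot$, because integration against a Schwartz function on $\Sym_m(F_S)$ preserves $\cV_m$. Lemmas \ref{lem:reduce} and \ref{lem:kirillov} apply, with the same proofs, to functionals on $\cM_m^S$ given by Fourier coefficients.

Let $\cB_m(\pi)$ be the span of the functions $\iota(h)$ for all $S$, $\iota\in\cM^S_m$ and $h\in I_m^S$. It is stable under right translation and contains $\cA_m(\pi)$.

\begin{lemma}\label{lem:descent}
Let $V\subset\cB_m(\pi)$ be a subspace stable under right translation, $m=r+n$ and $R\in X_r(F)$. The functions $\FJ_R(\varphi,\phi)$ with $\varphi\in V$ span a stable subspace $V'$ of $\cB_n(\pi\otimes\chi_{\det R})$. For $T\in\Sym_n(F)$, the functional $W_T$ is nonzero on $V'$ if and only if $W_{R\oplus T}$ is nonzero on $V$.
\end{lemma}

\begin{proof}
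The map $\FJ_R$ is $U_r(\A)$-invariant and $\Mp_n(\A)$-equivariant. Apply Proposition \ref{prop:dps}(2) outside a large set $S$, and use \eqref{eq:unfold}.
\end{proof}

\begin{lemma}\label{lem:inj}
Let $\iota\in\cM_m^S$. If $W_\xi(\iota(h))=0$ for all $\xi\in X_m(F)$ and $h\in I_m^S$, then $\iota=0$.
\end{lemma}

\begin{proof}
Fix $v\notin S$ and $0\neq\Phi\in C_c^\infty(X_m(F_v))$. Choose $h$ with $\Phi\cdot h\neq0$, and put $\varphi=\iota(\Phi\cdot h)$. For $g\in\Mp_m(\A^{S\cup\{v\}})$ and every $\xi\in\Sym_m(F)$, singular or not,
\[W_\xi(g,\varphi)=\Phi(\xi)W_\xi(\iota(gh))=0.\]
Thus $\varphi$ vanishes on $Sp_m(F)\Mp_m(\A^{S\cup\{v\}})$, which is dense by weak approximation. So $\iota$ has a nonzero kernel, and it vanishes because $I_m^S$ is irreducible.
\end{proof}

\begin{lemma}\label{lem:klingen}
The constant term $\varphi_{U_1}$ of every $\varphi\in\cB_m(\pi)$ along $Q_1$ is zero.
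\end{lemma}

\begin{proof}
Fix $g$. For $y\in\A^\times$ put $p=\tm(y\oplus1_{m-1})$ and
\[\Psi(y)=\gamma(p)^{-m}|y|^{-(m+1)/2}\varphi_{U_1}(pg).\]
This is a continuous function on $\A^\times/F^\times$. Let $\tau_y$ denote translation by $y$. By Proposition \ref{prop:dps}(3) with $r=1$, for large $S$ the function $\Psi$ is killed by
\[(\tau_y-\mu_v(y))(\tau_y-\mu_v(y)^{-1})\qquad(v\notin S,\ y\in F_v^\times).\]
The continuous functions killed by these operators form a closed translation invariant space. Suppose that it is nonzero. The group $\A^\times/F^\times$ is the product of $\RR$ and a compact group, and every nonzero closed translation invariant subspace of $C(\RR)$ contains an exponential \cite{Sc}. Projecting first to a character of the compact factor, we find a Hecke quasi-character $\nu$ in our space. Then $\nu_v\in\{\mu_v,\mu_v^{-1}\}$ for almost all $v$. This contradicts the cuspidality of $\pi$, by the classification theorem of Jacquet and Shalika \cite{JS}.
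\end{proof}

\subsection{The case $m=1$}

For $t\in F_S^\times$ put $\delta_S(t)=\prod_{v\in S}\delta_v(t_v)$. Since $\delta_v=1$ outside $S$, we have $\delta_S(t)=1$ for every $t\in F^\times$ with $c_t\neq0$.

\begin{lemma}\label{lem:rankone}
\begin{enumerate}
\item $\cM_1^S$ is the subspace $\bigoplus_{\prod s_v=1}\otimes_{v\in S}\sigma_v^{s_v}$ of $\otimes_{v\in S}\Sigma_v$, and $W_t(u(h))=c_t\Lambda_t(u)w^S_t(h)$ for $u\in\cM_1^S$, $h\in I_1^S$ and $t\in F^\times$.
\item If $t\in F_S^\times$ and $\delta_S(t)=1$, then $c_{t'}\neq0$ for some $t'\in F^\times\cap tF_S^{\times2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:klingen} the elements of $\cB_1(\pi)$ are cuspidal. Having uniform moderate growth, they decrease rapidly with all their derivatives, so they are smooth vectors in the cuspidal spectrum. Elementary theta series do not contribute, as $|\re\mu_v|<\frac12$. Now (1) follows from \S\ref{ssec:wald} and strong multiplicity one for $\GL_2$.

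Part (2) is due to Waldspurger \cite{W2}. To prove it, use Lemma \ref{lem:kirillov}(1) to choose $0\neq u\in\cM_1^S$ such that $t'\mapsto\Lambda_{t'}(u)$ is supported in $tF_S^{\times2}$, and apply Lemma \ref{lem:inj}.
\end{proof}

\subsection{Singular coefficients and descent}

\begin{lemma}\label{lem:singular}
Let $V\subset\cB_m(\pi)$ be stable under right translation. Let $m=r+n$ with $r\geq0$ and $n\geq1$, and let $R\in X_r(F)$. If $W_{R\oplus0_n}$ is nonzero on $V$, then $n$ is even and $W_{R\oplus H\oplus\cdots\oplus H}$, with $n/2$ copies of $H$, is nonzero on $V$.
\end{lemma}

\begin{proof}
By induction it suffices to show that $n\geq2$ and that $W_{R\oplus H\oplus0_{n-2}}$ is nonzero on $V$. By Lemma \ref{lem:descent} we may assume that $r=0$. Take $\varphi\in V$ whose constant term along $P_n$ is nonzero. We denote the roots of $Sp_n$ by $\pm e_i\pm e_j$ as usual.

Expand this constant term along the abelian group generated by the root groups of $e_1-e_j$, $j\geq2$. The zeroth coefficient vanishes by Lemma \ref{lem:klingen}. Hence $n\geq2$, and some nontrivial character has a nonzero coefficient. Conjugating by $\GL_{n-1}(F)$, we may suppose that it is nontrivial only on the root group of $e_1-e_2$. In particular $\varphi$ has a nonzero coefficient along the abelian group with roots
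\[e_1-e_2\qquad\text{and}\qquad e_i+e_j\quad(i,j\neq2),\]
for a character which is nontrivial only on the first root group.

The Weyl element $e_2\mapsto-e_2$ carries this group into $\fn(\Sym_n)$. Therefore $W_\xi$ is nonzero on $V$ for some $\xi$ with $\xi_{12}\neq0$ and $\xi_{ij}=0$ for all $i,j\neq2$. This quadratic form is a product of two independent linear forms, so it is equivalent to $H\oplus0_{n-2}$.
\end{proof}

\begin{proposition}\label{prop:exist}
If $\xi\in X_m(F)$ and $c_{\det\xi}\neq0$, then $W_\xi$ is nonzero on $\cB_m(\pi)$.
\end{proposition}

\begin{proof}
The representation $\tau=\pi\otimes\chi_{\det\xi}$ has trivial central character, and $L(\frac12,\tau)\neq0$. Let $\Delta(\tau,m)$ be the Speh representation in the discrete spectrum of $\GL_{2m}(\A)$. Under these two conditions, the Eisenstein series on $Sp_{2m}(\A)$ induced from $\Delta(\tau,m)|\det|^s$ on $P_{2m}$ has a simple pole at $s=m/2$, and its residues are square-integrable (\cite{JLZ}; see also \cite[\S1]{Liu}).

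Let $V$ be the space of smooth vectors of an irreducible summand of this residual representation. Its cuspidal support is
\[\tau|\det|^{m-1/2}\otimes\tau|\det|^{m-3/2}\otimes\cdots\otimes\tau|\det|^{1/2}\]
on the Levi subgroup $\GL_2^m$. Hence its constant term along $P_{2m}$ is nonzero. At almost every place it has the same Satake parameter as the irreducible representation induced from the character $(\mu_v\chi_{\det\xi})\circ\det$ of $P_{2m}$. Since $\gamma^{2m}=\chi_{-1}^m\circ\det$, we get $V\subset\cB_{2m}(\pi\otimes\chi_{\det(-\xi)})$.

The form $(-\xi)\oplus\xi$ is hyperbolic, so $W_{(-\xi)\oplus\xi}$ is nonzero on $V$ by Lemma \ref{lem:singular}. Now apply Lemma \ref{lem:descent} with $R=-\xi$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The nondegenerate Fourier coefficients}\label{sec:rigid}

Let $m\geq2$. This section proves the following statement.

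\begin{proposition}\label{prop:rigid}
There is a compatible system $(w_\xi)_{\xi\in X_m(F_S)}$ on $\cM^S_m$ such that
\begin{equation}\label{eq:rigid}
W_\xi(\iota(h))=c_{\det\xi}\,w_\xi(\iota)\,w^S_\xi(h)\qquad(\xi\in X_m(F),\ \iota\in\cM^S_m,\ h\in I^S_m).
\end{equation}
Its common kernel is zero, and $w_\xi=0$ unless $\delta_S(\det\xi)=1$.
\end{proposition}

For each $\xi\in X_m(F)$ the uniqueness of $w^S_\xi$ gives a functional $\alpha_\xi$ on $\cM_m^S$ with $W_\xi(\iota(h))=\alpha_\xi(\iota)w_\xi^S(h)$. The task is to compare $\alpha_\xi$ and $\alpha_{\xi'}$ when $\xi$ and $\xi'$ are equivalent over $F_S$ but not over $F$.

\subsection{Reduction to rank one}

\begin{lemma}\label{lem:FJ}
Let $R\in X_{m-1}(F)$, $\iota\in\cM_m^S$ and $\phi\in\cS(F_S^{m-1})$. There is $u\in\cM_1^S$ such that for all $t\in F^\times$ and $g\in\Mp_1(F_S)$
\[|t|_S^{(1-m)/4}J(\alpha_{R\oplus t};g\iota,\omega_R(g)\phi)=c_{t\eta}\Lambda_{t\eta}(g^\eta u).\]
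In particular $\alpha_\xi=0$ if $c_{\det\xi}=0$.
\end{lemma}

\begin{proof}
For $v\notin S$ let $\beta_v:I_m(\mu_v)\otimes\overline{\omega_R}\to I_1(\mu_v)$ assign to a pair of vectors the vector in \eqref{eq:b}. This map is nonzero and $U_{m-1}(F_v)$-invariant, and it carries the action of $g$ to that of $g^\eta$. By Proposition \ref{prop:dps}(2) it identifies the coinvariants with $I_1(\mu_v)$. For almost all $v$ it sends the product of the unramified vectors to the normalized spherical vector, as one sees from \eqref{eq:b} with $t=1$ and Proposition \ref{prop:dps}(1). So $\beta^S=\otimes_{v\notin S}\beta_v$ is defined.

The invariance properties of $\FJ_R$ now give $u\in\cM_1^S$ such that
\[\FJ_R(\iota(h),\phi\otimes\phi^S)(g)=u\bigl(\beta^S(h\otimes\overline{\phi^S})\bigr)(g^\eta)\]
for all $h$, $\phi^S$ and $g$. Take the $t$-th Fourier coefficient at $g\in\Mp_1(F_S)$, and put $B=w^S_{t\eta}(\beta^S(h\otimes\overline{\phi^S}))$. By \eqref{eq:unfold} and \eqref{eq:b} the left side gives
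\[J(\alpha_{R\oplus t};g\iota,\omega_R(g)\phi)\cdot B\prod_{v\notin S}|t|_v^{(m-1)/4}.\]
By Lemma \ref{lem:rankone}(1) the right side gives $c_{t\eta}\Lambda_{t\eta}(g^\eta u)B$. We can choose $h$ and $\phi^S$ with $B\neq0$, and the product formula yields the identity. The last assertion follows because $\phi$ is arbitrary and every $\xi$ can be diagonalized over $F$.
\end{proof}

\subsection{A lemma on quadratic forms}

Put $X^*=\{\xi\in X_m(F)\mid c_{\det\xi}\neq0\}$.

\begin{lemma}\label{lem:chain}
Let $\xi,\xi'\in X^*$ be equivalent over $F_S$. There is $\xi''\in X^*$ which is equivalent to them over $F_S$ and adjacent to both over $F$.
\end{lemma}

\begin{proof}
We use the Hasse invariant $\prod_{i<j}(a_i,a_j)$ of $a_1\oplus\cdots\oplus a_m$. Choose a finite set $S'\supsetneq S$ outside which $\xi$ and $\xi'$ have Hasse invariant $1$. A nonarchimedean local field has at least four square classes. Hence Lemma \ref{lem:rankone}(2), applied to $S'$, gives $d\in F^\times$ with $c_d\neq0$ such that $d\in(\det\xi)F_S^{\times2}$ and such that, for $v\in S'\setminus S$, the square class of $d$ in $F_v$ differs from those of $\det\xi$, $\det\xi'$ and $-1$.

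We prescribe local forms of determinant $d$ modulo squares. For $v\in S$ take $\xi$, and for $v\notin S'$ take $1_{m-1}\oplus d$. For $v\in S'\setminus S$ both Hasse invariants are available, since $m\geq2$ and $-d$ is not a square. Choose them so that the product of all the Hasse invariants is $1$. By \cite[72:1]{OM} there is $\xi''\in X_m(F)$ with these localizations, and $\xi''\in X^*$ by \eqref{eq:cta}.

At each place, $\xi''$ is either isometric to $\xi$, or the place is finite and the determinants lie in different square classes. The same holds for $\xi'$. Lemma \ref{lem:adj} completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:rigid}}

For $\xi\in X^*$ put $\lambda_\xi=\alpha_\xi/c_{\det\xi}$. By an \emph{arrow} from $\xi$ to $\xi'$, where $\xi,\xi'\in X^*$, we mean an element $a\in\GL_m(F_S)$ with $\xi[a]=\xi'$ in $X_m(F_S)$. Call it \emph{good} if
\[\lambda_\xi\circ p=\gamma(p)^m\mu_{\det\xi}(\det a)^{-1}\lambda_{\xi'}\qquad(p=\tm(a)\in\Mp_m(F_S)).\]
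Products and inverses of good arrows are good. We show in four steps that all arrows are good.

(i) Arrows in $\GL_m(F)$ are good. Indeed, $W_\xi(\fm(a)\varphi)=W_{\xi[a]}(\varphi)$ for rational $a$. Separate the components in $S$ from those outside $S$, and use (a) for $w^S_\xi$, the relation \eqref{eq:cta}, and the triviality of $\gamma$ on $P_m(F)$.

(ii) An arrow $1_{m-1}\oplus y$ from $R\oplus t$ to $R\oplus t'$ is good. Here $t'=ty^2$ with $y\in F_S^\times$. Apply Lemma \ref{lem:FJ} to $t$ with $g=p=\tm(y)$, and to $t'$ with $g=1$. By \eqref{eq:Jp} and \eqref{eq:Lambda} the two identities give
\[J(\lambda_{R\oplus t}\circ p;\iota,\phi)=\gamma(p)^m\mu_{t\eta}(y)^{-1}J(\lambda_{R\oplus t'};\iota,\phi)\]
for all $\iota$ and $\phi$, as required.

(iii) Arrows from $\xi$ to itself are good. By (i) we may suppose that $\xi$ is diagonal. The good ones form a closed subgroup of the orthogonal group $\mathrm O_\xi(F_S)$. By (i) it contains $\SO_\xi(F)$, which is dense in $\SO_\xi(F_S)$ by weak approximation. By (ii) it contains $1_{m-1}\oplus y$ for all $y\in\{\pm1\}^S$. So it is the whole group.

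(iv) If two adjacent elements of $X^*$ are equivalent over $F_S$, then they are equivalent over $F$ to $R\oplus t$ and $R\oplus t'$ with $t'/t\in F_S^{\times2}$. By (i) and (ii) they are joined by a good arrow. By Lemma \ref{lem:chain}, any two elements of $X^*$ which are equivalent over $F_S$ are joined by a good arrow. By (iii), every arrow is good.

Consequently $(\lambda_\xi)_{\xi\in X^*}$ extends uniquely to a family $(w_\xi)$ satisfying (a) on the orbits in $X_m(F_S)$ which meet $X^*$. These orbits satisfy $\delta_S(\det\xi)=1$. Put $w_\xi=0$ on the other orbits. Then \eqref{eq:rigid} holds, both sides being zero if $c_{\det\xi}=0$. The common kernel is zero by Lemma \ref{lem:inj}.

It remains to check (b). Every form over $F_S$ is equivalent to a rational one, so by Lemma \ref{lem:reduce} we may suppose that $R$ is rational. Take $u$ from Lemma \ref{lem:FJ}. Then \eqref{eq:b} holds for all $t\in F^\times$ with $c_{t\eta}\neq0$. By Lemmas \ref{lem:reduce} and \ref{lem:rankone}(2) it holds for all $t\in F_S^\times$ with $\delta_S(t\eta)=1$. If $\delta_S(t\eta)=-1$, then $w_{R\oplus t}=0$, and $\Lambda_{t\eta}$ vanishes on $\cM_1^S$ by Lemma \ref{lem:rankone}(1). \qed

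%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs of Theorems \ref{thm:local}, \ref{thm:global} and \ref{thm:cusp}}

We continue to assume that $m\geq2$, except in \S\ref{ssec:exist}. Let $K_\infty$ be a maximal compact subgroup of the archimedean part of $\Mp_m(\A)$.

\subsection{Square-integrability}

\begin{proposition}\label{prop:L2}
The $K_\infty$-finite elements of $\cB_m(\pi)$ are square-integrable automorphic forms. Consequently they make up $\cA_m(\pi)$.
\end{proposition}

\begin{proof}
The center $\mathfrak z$ of the enveloping algebra acts on $\cM_m^S$, commuting with $\Mp_m(F_S)$ and with the operators $\Phi\cdot$. Let $w$ be the system of Proposition \ref{prop:rigid}. By Lemma \ref{lem:kirillov}(2) each nonzero $w_\xi$ transforms under a character of $\mathfrak z$, which by (a) depends only on the orbit of $\xi$. There are finitely many orbits, and the common kernel is zero. So an ideal of finite codimension in $\mathfrak z$ kills $\cM_m^S$. Thus a $K_\infty$-finite $\varphi\in\cB_m(\pi)$ is an automorphic form.

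The normalized constant term of $\varphi$ along $Q_r$ is a finite sum of generalized eigenfunctions $\varphi_\nu$ for the center of $\GL_r(\A)$, with eigencharacters $\gamma^m\nu$, where $\nu$ is a Hecke quasi-character. By Langlands' criterion \cite[I.4.11]{MW}, $\varphi$ is square-integrable if for all $r$ we have $\varphi_\nu=0$ whenever $\re\nu\geq0$.

Suppose that $\varphi_\nu\neq0$ and $\re\nu\geq0$. We can compute $\re\nu$ at a place $v$ outside a large set $S$. By Proposition \ref{prop:dps}(3),
\[\re\nu=a\Bigl(\re\mu_v-\frac{m-a}2\Bigr)+b\Bigl(-\re\mu_v-\frac{m-b}2\Bigr)\]
for each index $(a,b)$ which contributes to the generalized $\gamma^m\nu_v$-eigenspace of the Jacquet module. As $|\re\mu_v|<\frac12$, this is negative unless $a=m$ or $b=m$. Hence $r=m$, and that eigenspace has only one dimensional constituents. The perfect group $\SL_m(F_v)$ acts trivially on it.

So $\varphi_\nu$ is left invariant under $\fm(\SL_m(F_v))$, as well as under $\fm(\SL_m(F))$ and $\fn(\Sym_m(\A))$. Since $F+F_v$ is dense in $\A$, it is left invariant under $U_1(\A)$. It is therefore the $\nu$-component of the normalized constant term of $\varphi$ along $P_m\cap Q_1$, which vanishes by Lemma \ref{lem:klingen}. This contradiction proves the first assertion. The second follows because a square-integrable automorphic form generates a semisimple module.
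\end{proof}

\subsection{Proof of Theorem \ref{thm:global}}

Let $\Pi=\otimes'_v\Pi_v$ be irreducible, and let $i$ be an embedding of it into $\cA_m(\pi)$. By Proposition \ref{prop:L2}, $i$ extends to the smooth vectors, with values in $\cV_m$. For large $S$ it gives an embedding of $\Pi_S=\otimes_{v\in S}\Pi_v$ into $\cM_m^S$. Proposition \ref{prop:rigid} provides a nonzero compatible system $w$ on $\Pi_S$, which we now factor.

Fix $v\in S$, and mark objects over $S\setminus\{v\}$ by a prime. We claim that for all $\xi'$ and $f'$ the functionals
\begin{equation}\label{eq:freeze}
f_v\longmapsto w_{(\xi_v,\xi')}(f_v\otimes f')\qquad(\xi_v\in X_m(F_v))
\end{equation}
form a compatible system on $\Pi_v$. By (a) we may suppose that $\xi'=R'\oplus t'$. First replace $f'$ by $\int\overline{\phi'(x)}\fu(x)f'\,dx$, where $\phi'$ is smooth and compactly supported. Then (b) for \eqref{eq:freeze} follows from (b) for $w$ with $\phi=\phi_v\otimes\phi'$, on applying $\Lambda_{t'\det R'}$ to the factors of $u$ away from $v$. Now let $\phi'$ run through an approximate identity. By Proposition \ref{prop:unique}(2) the compatible systems on $\Pi_v$ form a space of dimension at most one, which is closed under pointwise limits. The claim follows.

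Since $w\neq0$, each $\Pi_v$ carries a nonzero compatible system. By Proposition \ref{prop:unique}, $\Pi_v=A_m(\pi_v,\Omega_v)$ for a class $\Omega_v$. Moreover $w_\xi(\otimes_vf_v)$, as a function of any one pair $(\xi_v,f_v)$, is proportional to $w_{\xi_v}(f_v)$. Hence
\[w_\xi(\otimes_{v\in S}f_v)=C\prod_{v\in S}w_{\xi_v}(f_v)\]
for a constant $C\neq0$. Together with \eqref{eq:rigid} this proves \eqref{eq:main}. The family $\Omega$ is coherent by the last assertion of Proposition \ref{prop:rigid}.

If two embeddings of $\Pi$ are scaled so that \eqref{eq:main} holds, their difference vanishes by Lemma \ref{lem:inj}. So the multiplicity is one. Different families give nonisomorphic representations by Proposition \ref{prop:unique}(4).

Conversely, let $\Omega$ be coherent. By weak approximation there is a diagonal $\xi\in X_m(F)$ lying in every $\Omega_v$. By Lemma \ref{lem:rankone}(2) we can change its last entry, within its square class over $F_S$, so that $c_{\det\xi}\neq0$. By Proposition \ref{prop:exist}, $W_\xi$ is nonzero on $\cB_m(\pi)$. Expanding into $K_\infty$-types and using Proposition \ref{prop:L2}, we see that it is nonzero on some summand $A_m(\pi,\Omega')$ of $\cA_m(\pi)$. By \eqref{eq:main}, $\xi\in\Omega'_v$ for all $v$, and therefore $\Omega'=\Omega$. \qed

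\subsection{End of the proof of Theorem \ref{thm:local}}\label{ssec:exist}

Principal series at finite places are covered by Proposition \ref{prop:dps}(1). Let $\pi_v$ be a discrete series. Choose a finite place $v'\neq v$ and a supercuspidal representation $\pi_{v'}$. There is a cuspidal representation $\pi$ with these two components. Indeed, let $D$ be the quaternion algebra ramified exactly at $v$ and $v'$. The group $D_v^\times/F_v^\times\times D_{v'}^\times/F_{v'}^\times$ is compact, so each of its irreducible representations occurs in the automorphic forms on $D^\times$ with trivial central character, and we apply the Jacquet-Langlands correspondence.

Classes of both signs exist at $v'$. Hence any class $\Omega_v$ belongs to a coherent family. By Theorem \ref{thm:global}, $A_m(\pi_v,\Omega_v)$ exists and is a component of a square-integrable representation, so it is unitary. \qed

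\subsection{Proof of Theorem \ref{thm:cusp}}

By \eqref{eq:main}, condition (3) says that $W_\xi$ vanishes on $A_m(\pi,\Omega)$ for all isotropic $\xi\in X_m(F)$. Thus (3) implies (2) by Lemma \ref{lem:singular}.

Every $U_r$ contains the elements $\fn(b)$ with $b$ supported in the first row and column. The constant term along this subgroup is a sum of coefficients $W_\xi$ in which the first row of $\xi$ is zero. So (2) implies (1).

Assume (1). Let $\xi=H\oplus\xi_1$ be nondegenerate, and put $a_y=y\oplus y^{-1}\oplus1_{m-2}$ for $y\in\A^\times$. Then $\xi[a_y]=\xi$ and $\det a_y=1$. By \eqref{eq:main} and (a),
\[|W_\xi(\tm(a_y),\varphi)|=|W_\xi(\varphi)|\]
for all $\varphi$ in our representation. Right multiplication by $\fn(b)\fm(a_y)$ multiplies the $(m+1)$-th standard row vector by $y^{-1}$. By Mahler's criterion, $\fn(b)\fm(a_y)$ leaves every compact subset of $Sp_m(F)\backslash Sp_m(\A)$ as $|y|\to\infty$, uniformly in $b$. A cusp form tends to zero at infinity, so $W_\xi(\varphi)=0$. This proves (3).

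If some $\Omega_v$ consists of anisotropic forms, then (3) is vacuously true. Suppose that $m\geq3$ and that every $\Omega_v$ contains an isotropic form. By weak approximation there is a diagonal $\xi_1\in X_{m-2}(F)$ such that $\xi=H\oplus\xi_1$ lies in every $\Omega_v$. Changing the last entry by Lemma \ref{lem:rankone}(2), we can arrange that $c_{\det\xi}\neq0$, so (3) fails.

Finally, an anisotropic form of rank at least $5$ over $F_v$ is a definite real form. The last assertion therefore follows from Lemma \ref{lem:classes}. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Hilbert-Siegel cusp forms}

\subsection{The archimedean component}

Let $k=\RR$ and $\psi(x)=e^{2\pi\sqrt{-1}x}$. Let $\pi$ be the discrete series of weight $2\kappa\geq2$, and $X_m^+$ the class of positive definite forms. Its sign is $(-1)^\kappa$. Put $\ell=\kappa+\frac m2$.

Since $\ell>\frac{m-1}2$, the irreducible unitary lowest weight representation $\mathfrak D_m$ of scalar weight $\ell$ is realized on $L^2(X_m^+,(\det\xi)^{-(m+1)/2}d\xi)$ by \cite{RV}. The Siegel parabolic subgroup acts by
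\[(\fn(b)pf)(\xi)=\psi^\xi(b)\gamma(p)^{2\ell}f(\xi[a])\qquad(p=\tm(a)),\]
and the lowest weight vector is $f_m(\xi)=(\det\xi)^{\ell/2}e^{-2\pi\tr\xi}$. By Sobolev's lemma, evaluation at $\xi\in X_m^+$ is a continuous functional $w_\xi$ on the smooth vectors. Put $w_\xi=0$ for $\xi\notin X_m^+$. Let $\jmath$ be the automorphy factor of weight $\frac12$, and $\mathbf i=\sqrt{-1}\,1_m$. Then
\begin{equation}\label{eq:hol}
w_\xi(gf_m)=(\det\xi)^{\ell/2}e^{2\pi\sqrt{-1}\tr(\xi g(\mathbf i))}\jmath(g,\mathbf i)^{-2\ell}.
\end{equation}
We have $\sigma^{\delta(1)}=\mathfrak D_1$ by \cite{W2}. For $t>0$ we take $\mu_t=\sgn^\kappa$ and let $\Lambda_t$ be evaluation at $t$.

\begin{lemma}\label{lem:hol}
The family $(w_\xi)$ is a compatible system. Hence $A_m(\pi,X_m^+)=\mathfrak D_m$.
\end{lemma}

\begin{proof}
Condition (a) holds because $\gamma^{2\ell}=\gamma^m\cdot\sgn^\kappa\circ\det$. In (b) we may suppose that $R$ is positive definite, since otherwise we can take $u=0$. Put $\phi_R(x)=e^{-2\pi R[x]}$, and let $f=\tm(a\oplus1)f_m$ with $a\in\GL_{m-1}(\RR)$. As in \cite[\S7.5]{IY}, formula \eqref{eq:hol} gives, for $t>0$ and $g\in\Mp_1(\RR)$,
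\[w_{R\oplus t}(\fu(x)gf)=C\,t^{(m-1)/4}\Lambda_t(gf_1)\,\omega_R(g)\phi_R(x),\]
with $C$ independent of $t$, $x$ and $g$. As $\omega_R$ is unitary, the left side of \eqref{eq:b} equals $C\langle\phi_R,\phi\rangle\Lambda_t(gf_1)$. So \eqref{eq:b} holds with $u$ a multiple of $\tm(\sqrt\eta)^{-1}f_1$. For $t<0$ both sides vanish.

The vectors $f$ for which (b) holds with this $R$ and all $\phi$ form a subspace $V$ stable under $\Mp_1(\RR)U_{m-1}(\RR)$. It thus contains the translates of $f_m$ under the cover of $Q_{m-1}(\RR)$. These span a dense subspace, by the Iwasawa decomposition. It remains to show that $V$ is closed.

Let $E$ be the quotient of $\mathfrak D_m\otimes\overline{\omega_R}$ by the common kernel of the functionals on the left of \eqref{eq:b}, for all $t$ and $g$. Let $\Gamma\subset E\oplus\Sigma$ be the set of pairs satisfying \eqref{eq:b}. It is a closed subrepresentation, where $g$ acts on $\Sigma$ by $g^\eta$. It projects injectively to $\Sigma$, so it is admissible of finite length. By the Casselman-Wallach theorem its image in $E$ is closed. Hence $V$ is closed.
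\end{proof}

\subsection{Proof of Theorem \ref{thm:hol}}

At each real place let $\pi_v$ be the discrete series of weight $2\kappa_v$, and put $\Omega_v=X_m^+$. The sign condition in the theorem says that $\Omega$ is coherent. The space $\mathfrak C^{(m)}_{\kappa+m/2}$ consists of the lowest weight vectors in the $\otimes_{v\mid\infty}\mathfrak D_{m,v}$-isotypic part of the space of cusp forms. By Lemma \ref{lem:hol}, the multiplicity in question is therefore the cuspidal multiplicity of $\Pi=\otimes'_vA_m(\pi_v,\Omega_v)$.

Suppose that $\pi=\otimes'_v\pi_v$ is cuspidal and that $\Omega$ is coherent. By Theorems \ref{thm:global} and \ref{thm:cusp}, $\Pi$ is cuspidal, has multiplicity one, and has no singular Fourier coefficient. The expansion follows from \eqref{eq:main} and \eqref{eq:hol}.

Conversely, suppose that $\Pi$ is cuspidal. Choose a nonzero $\varphi\in\Pi\cap\mathfrak C^{(m)}_{\kappa+m/2}$ and a totally positive definite $R\oplus t$ such that $W_{R\oplus t}(\cdot,\varphi)\neq0$. By \eqref{eq:unfold}, some $\FJ_R(\varphi,\phi)$ is nonzero, and it is cuspidal because $W_{R\oplus0}(\cdot,\varphi)=0$. By Proposition \ref{prop:dps}(2), some irreducible cuspidal representation of $\Mp_1(\A)$ therefore has component $I_1(\mu_v\chi_{\det R})$ at almost all $v$. It is not made of elementary theta series, since $|\re\mu_v|<\frac12$.

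By \S\ref{ssec:wald} there is a cuspidal representation $\pi'$ of $\PGL_2(\A)$ with $\pi'_v\simeq\pi_v$ for almost all $v$. Then $\Pi\subset\cA_m(\pi')$, so $\Pi\simeq A_m(\pi',\Omega')$ for a coherent family $\Omega'$. Theorem \ref{thm:local} gives $\pi'_v\simeq\pi_v$ and $\Omega'_v=\Omega_v$ for all $v$. \qed

\begin{remark}\label{rem:IY}
\begin{enumerate}
\item Let $\pi_v$ be the special subrepresentation of $I(\mu,\mu^{-1})$, where $\mu^2=|\cdot|$. By \cite[\S\S5.2, 7.4]{IY} and the proof of Proposition \ref{prop:dps}(1), the Jacquet integrals form a compatible system on the irreducible subrepresentation of $I_m(\mu)$. Its support is the class $\{\xi\mid\chi_{\det\xi}\neq\mu|\cdot|^{-1/2}\}$, which has sign $\mu(-1)$. This is the local component used in \cite{IY}. The other classes at such a place give further liftings.
\item By Lemma \ref{lem:kirillov}(1), the factor $w_\xi(f_v)$ at a ramified finite place can be any function in $C_c^\infty(\Omega_v)$. Taking spherical vectors at the other finite places, one obtains from Theorem \ref{thm:hol} nonzero cusp forms whose expansion at $\Delta=1$ involves only the $c_t$, unramified Jacquet integrals and these test functions.
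\end{enumerate}
\end{remark}

\end{document}
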